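\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\vf}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The Spectral Gap of the Apollonian Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How close to the base eigenvalue $0.9065\dots$ can a second Laplace eigenvalue of a congruence subgroup of the Apollonian group come? We show that the entire congruence tower has exactly one other eigenvalue below $\frac{15}{16}$. It has multiplicity four, it occurs precisely when $5$ divides the level, and it comes from the symmetry group of the $600$-cell. Thus the optimal uniform spectral gap is the gap at level $5$. For the subgroups which govern bends in arithmetic progressions, the bound $\frac{15}{16}$ holds at every level.
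\end{abstract}
\maketitle

\section{Introduction}
Since Sarnak's letter to Lagarias~\cite{Sarnak}, the arithmetic of Apollonian circle packings has been studied through the spectra of infinite-volume quotients of $\h^3$. The sieve bounds of Kontorovich and Oh~\cite{KO} and the density-one theorem of Bourgain and Kontorovich~\cite{BK} both rest on a spectral gap which is uniform over congruence subgroups. Such a gap comes from the work of Bourgain, Gamburd and Sarnak~\cite{BGS} for square-free levels, and was proved for all levels by Varj\'u~\cite[Appendix]{BK}; see \cite{FSZ, Sarkar} for other groups. These theorems do not give its value. The numerical gaps of Gamburd~\cite{Gamburd}, Magee~\cite{Magee} and Calder\'on--Magee~\cite{CM} require a limit set of large dimension, and do not apply to the Apollonian group. For the full symmetry group of the packing, Kelmer, Kontorovich and Lutsko~\cite{KKL} answered a question of Sarnak by showing that the base eigenvalue is the only eigenvalue.

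Our question concerns the whole tower: \textit{what is the uniform spectral gap of the Apollonian group?} For $SL(2,\Z)$ the expected answer is Selberg's eigenvalue conjecture. For the Apollonian group the analogue of that conjecture turns out to be false, and we identify the extremal eigenfunctions. We start from the picture which Athreya, Cobeli and Zaharescu~\cite{ACZ} used to compute radial densities. Each circle of the packing carries a modular surface, and the tangent circles account for the proportion $3/\pi$ of its area. Over that part we can separate variables. What remains is small enough to be controlled by known bounds for $SL(2,\Z)$.

\subsection{The Apollonian Group}
The bends $\mathbf b=(b_1,\dots,b_4)$ of four mutually tangent circles form a \emph{Descartes quadruple}, that is, a zero of $2\sum b_i^2-(\sum b_i)^2$. The \emph{Apollonian group} $\A\subset GL(4,\Z)$ is generated by the four reflections $b_i\mapsto 2\sum_{j\ne i}b_j-b_i$. It preserves this form, and so acts on $\h^3$. Its limit set has dimension $\delta=1.305686\dots$~\cite{VW}.

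Let $\Gamma\subset\A$ have finite index. By \cite{LP, Sullivan}, the spectrum of the Laplacian on $L^2(\Gamma\backslash\h^3)$ below $1$ consists of finitely many eigenvalues. The smallest is simple and equals
\[
\lambda_0=\delta(2-\delta)=0.906555\dots
\]
We write $\lambda_1(\Gamma)$ for the next point of the spectrum.

\subsection{Congruence Subgroups}
Let $\A(q)=\{\gamma\in\A:\gamma\equiv I \bmod q\}$. Our main result is:

\begin{Theorem}\label{thm:main}
There is a number $\lambda_*$, with $0.917<\lambda_*<\frac{15}{16}$, such that the following holds for every $q\ge1$. The spectrum of $\A(q)\backslash\h^3$ in the interval $(\lambda_0,\frac{15}{16})$ is empty if $5\nmid q$, and consists of $\lambda_*$ with multiplicity four if $5\mid q$. In particular,
\[
\inf_{q\ge1}\lambda_1(\A(q))=\lambda_1(\A(5))=\lambda_*.
\]
\end{Theorem}

Sieving the bends of a given packing involves the larger groups $\A_{\mathbf b}(q)=\{\gamma\in\A:\gamma\mathbf b\equiv\mathbf b \bmod q\}$. For these there is no exception:

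\begin{Theorem}\label{thm:bends}
For every primitive integral Descartes quadruple $\mathbf b$ and every $q\ge1$,
\[
\lambda_1(\A_{\mathbf b}(q))\ge\frac{15}{16}.
\]
\end{Theorem}

\noindent
Writing $\lambda=s(2-s)$, this bound says that $s$ exceeds the tempered value by at most $\frac14$, exactly as in Selberg's $\frac3{16}$ theorem. We do not claim that $\frac{15}{16}$ is best possible once $\lambda_*$ is removed.

After fixing coordinates in \S\ref{sec:ford}, we isolate the exceptional representation in \S\ref{sec:number}. We treat all other representations in \S\ref{sec:general} and the exceptional one in \S\ref{sec:five}, where both theorems are deduced. The numerical constants were computed by hand, and we display enough of them for the computations to be repeated on a calculator.

\section{The Farey-Ford Packing}\label{sec:ford}

\subsection{Symmetries}\label{sec:sym}
Let $C_1=\R$ and $C_2=i+\R$, and let $C_3,C_4$ be the Ford circles at $0$ and $1$. The symmetry group $W$ of the packing they determine is the Coxeter group generated by
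\[
a(\zeta)=\bar\zeta+i,\qquad b(\zeta)=1/\bar\zeta,\qquad c(\zeta)=1-\bar\zeta,\qquad f(\zeta)=-\bar\zeta .
\]
Here $a,b,c$ permute the $C_i$ as $(12),(23),(34)$, while $f$ commutes with $a,b$ and is one of the generators of $\A$. Thus $W=\A\rtimes S_4$; see \cite{GLMWY, KKL}. The stabilizer of $C_1$ is $W_1=\langle b,c,f\rangle\cong PGL(2,\Z)$. The orientation-preserving subgroup $W^+\subset PSL(2,\Z[i])$ is generated by
\[
T=cf=\mat1101,\qquad S=bf=\mat0{-1}10,\qquad j=af=\mat i10{-i},
\]
and $aba=bab$ gives $jSj=\pm SjS$.

Let $W(q)$ consist of the elements of $W^+$ congruent to $\pm I$ modulo $q$. The four circles correspond to Hermitian matrices which span a sublattice of index $8$ among the Hermitian matrices over $\Z[i]$. The action on bends is dual to the action on this sublattice. Also $\A$ is trivial modulo $2$, while $S_4$ is faithful, and the only elements of $SL(2,\Z[i]/5)$ fixing all Hermitian matrices modulo $5$ are $\pm I$. Hence
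\begin{equation}\label{eq:levels}
W(16q)\subset\A(q),\qquad \A(5)\subset W(5).
\end{equation}

A \emph{congruence representation} is a finite-dimensional unitary representation $V$ of $W$ which is trivial on some $W(q)$. Its \emph{spectrum} is that of the Laplacian on functions $u:\h^3\to V$ with $u\circ\gamma=\gamma u$ which are square integrable modulo $W$. If $W(q)\subset\Gamma\subset W$, the spectrum of $\Gamma\backslash\h^3$ is the union of the spectra of the irreducible $V$, each taken $\dim V^\Gamma$ times. For the trivial representation we use:

\begin{Theorem}[Kelmer--Kontorovich--Lutsko~\cite{KKL}]\label{thm:kkl}
The only eigenvalue of $W\backslash\h^3$ below $1$ is $\lambda_0$.
\end{Theorem}

\subsection{Energy}
Write points of the upper half-space as $(x+iX,Z)$, and put
\[
y=\sqrt{X^2+Z^2},\qquad z=x+iy,\qquad \tau=\tanh t=X/y,\qquad \vf=\frac1{2y}.
\]
Then $t$ is the signed distance to the plane over $C_1$, and the metric is $dt^2+\cosh^2t\,|dz|^2/y^2$. A fundamental domain for $W$ is
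\[
D=\{z\in\F,\ -1<\tau\le\vf\},\qquad \F=\{0\le x\le\tfrac12,\ |z|\ge1\}.
\]
The wall $\tau=\vf$ lies in the plane $X=\frac12$, the mirror of $a$. On $\F$ we have $\vf\le1/\sqrt3$. We study the quadratic form
\[
Q(u)=2\int_D\Bigl(|\nabla u|^2-\frac{15}{16}|u|^2\Bigr)\,d\mathrm{vol}.
\]
Setting $w=u\cosh t$ and integrating by parts in $t$, we obtain
\begin{multline}\label{eq:Q}
Q(u)=2\int_\F\biggl[\int_{-1}^{\vf}\Bigl((1-\tau^2)|w_\tau|^2+\frac{|w|^2}{16(1-\tau^2)}+y^2|\nabla_zw|^2\Bigr)d\tau\\
-\vf\,|w(z,\vf)|^2\biggr]\frac{dx\,dy}{y^2}.
\end{multline}

\section{Number Theory}\label{sec:number}
Given a congruence representation $V$, let $P$ be the orthogonal projection onto the $W_1$-invariant vectors, and let $\rho(V)$ be the largest eigenvalue of $PaP$. This measures the correlation between vectors attached to two tangent circles. Since $\|P\frac{1+a}2\|^2=\|P\frac{1+a}2P\|\le\frac{1+\rho(V)}2$, we have
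\begin{equation}\label{eq:angle}
|(1-P)v|^2\ge\frac{1-\rho(V)}{1+\rho(V)}\,|Pv|^2\qquad\text{whenever } av=v.
\end{equation}
In this section we prove:

\begin{Theorem}\label{thm:rho}
There is exactly one nontrivial irreducible congruence representation $V_*$ with $\rho(V_*)>0.55$. It has dimension four, it is trivial on $W(5)$, and $\rho(V_*)=\cos\frac\pi5$.
\end{Theorem}

\subsection{A Hecke Operator}
We first recall a standard computation. Let $\mathcal O$ be $\Z_p$ or $\Z_7[i]$, with maximal ideal $\mathfrak p$ of index $n$. Take a finite-dimensional continuous unitary representation of $SL(2,\mathcal O)/\{\pm I\}$ without invariant vectors, and let $P_U$ project onto the vectors fixed by the upper unipotent group. Its range splits under the matrices $\mat\alpha00{1/\alpha}$ into eigenspaces for characters $\chi(\alpha)$ with $\chi(-1)=1$. The self-adjoint operator $\mathcal T=P_USP_U$ maps the $\chi$-space to the $\chi^{-1}$-space.

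\begin{lemma}\label{lem:hecke}
If $\chi=1$, then $-1/n\le\mathcal T\le0$ on the $\chi$-space. If $\chi$ has conductor $\mathfrak p^m$ with $m\ge1$, then $\mathcal T$ has norm at most $n^{-m/2}$ there.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector in the $\chi$-space. Suppose $\chi=1$, and let $P_I$ be the average over the matrices which are upper triangular modulo $\mathfrak p$. These form a subgroup of index $n+1$, and $\langle\gamma e,e\rangle=\langle Se,e\rangle$ off this subgroup. Averaging over $\gamma$ gives $n\langle Se,e\rangle+|P_Ie|^2=0$.

Suppose $\chi\ne1$, and put $\Phi(r)=\langle\mat10r1e,e\rangle$. If $\alpha=1+r'r$ is a unit, then
\[
\mat1{r'}01\mat10r1=\mat10{r/\alpha}1\mat\alpha00{1/\alpha}\mat1{r'/\alpha}01,
\]
so $\Phi(r)=\chi(\alpha)\Phi(r/\alpha)$. Hence $\Phi$ has mean zero on the elements of each valuation less than $m$, and $|\mathcal Te|^2=\int_{\mathcal O}\Phi\le n^{-m}$.
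\end{proof}

\subsection{Tangency at One Prime}
Let $G_p=SL(2,\Z[i]\otimes\Z_p)$ and $H_p=SL(2,\Z_p)$. The two square roots of $-1$ in $\Z_5$ give an isomorphism $\gamma\mapsto(\gamma_+,\gamma_-)$ from $G_5$ to $H_5\times H_5$.

\begin{lemma}\label{lem:local}
In a nontrivial irreducible representation of $G_p$, let $P_p$ project onto the $H_p$-invariant vectors. Every eigenvalue of $P_pjP_p$ lies in $[-\frac12,0.55]\cup\{1\}$, with one exception. The exception is $\cos\frac\pi5$, in the representation $\sigma\otimes\bar\sigma$ of $G_5$, for one particular two-dimensional representation $\sigma$ of $SL(2,\mathbb F_5)$.
\end{lemma}

\begin{proof}
Let $v$ be an $H_p$-invariant unit vector with $P_pjv=\rho v$. Then $-I=j^2$ acts trivially, so $\rho$ is real. As $jSj=\pm SjS$, the vectors $v,jv,Sjv$ have pairwise inner products $\rho$. Therefore $\rho\ge-\frac12$. We may assume $\rho<1$.

\emph{The case $p\ne5,7$.} We use the trickling-down argument of Oppenheim~\cite{Opp}. The vector $e=jv-\rho v$ is orthogonal to the $H_p$-invariants. It is fixed by $T$, since $jTj^{-1}=T^{-1}$. Moreover $|e|^2=1-\rho^2$ and $\langle Se,e\rangle=\rho-\rho^2$. A nontrivial even character of $\Z_p^\times$ has conductor at least $8$, so Lemma~\ref{lem:hecke} gives $\rho/(1+\rho)\le8^{-1/2}$. Thus $\rho<0.547$.

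\emph{The case $p=7$.} Write $j=\mat1i01d$ with $d=\mat i00{-i}$. Since $d$ normalizes $H_7$, we have $v=v_++v_-$, where $v_\pm$ are $H_7$-invariant and $dv_\pm=\pm v_\pm$. Conjugating by diagonal elements of $H_7$ gives $\rho=\langle Mdv,v\rangle$, where $M$ is the average of $\mat1{\alpha^2i}01$ over $\alpha\in\Z_7^\times$. Decompose under the group $\mat1{i\Z_7}01$, and let $E_0,E_1$ project onto the characters of conductor $1$ and $7$. Evaluating Gauss sums,
\[
M=E_0-\tfrac16E_1+\tfrac{i\sqrt7}6R,\qquad R=R^*,\quad R^2=E_1,
\]
where $d$ commutes with $E_0,E_1$ and anticommutes with $R$. Hence
\begin{align*}
\rho&\le|E_0v_+|^2-\tfrac16|E_1v_+|^2+\tfrac16|v_-|^2+\tfrac{\sqrt7}3|E_1v_+||v_-|\\
&\le|E_0v_+|^2+\tfrac{29}{78}|E_1v_+|^2+\tfrac{19}{36}|v_-|^2 .
\end{align*}
Now $E_0v_+=P_Uv_+$, with $P_U$ taken for $\mathcal O=\Z_7[i]$. Choose eight $H_7$-conjugates of $P_U$, one for each point of $\mathbb P^1(\mathbb F_7)$. By Lemma~\ref{lem:hecke} their pairwise products have norm at most $\frac17$, so their sum has norm at most $2$. Thus $|E_0v_+|^2\le\frac14|v_+|^2$, and
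\[
\rho\le\max\bigl(\tfrac14+\tfrac34\cdot\tfrac{29}{78},\ \tfrac{19}{36}\bigr)<0.53.
\]

\emph{The case $p=5$.} The representation is $\sigma\otimes\bar\sigma$ for a nontrivial irreducible representation $\sigma$ of $H_5$, and
\begin{equation}\label{eq:coef}
\langle\gamma v,v\rangle=\tr\sigma(\gamma_-^{-1}\gamma_+)/\dim\sigma .
\end{equation}
The element $j_-^{-1}j_+=\mat{-1}{2\sqrt{-1}}0{-1}$ has order $10$ modulo $5$. If $\sigma$ factors through $SL(2,\mathbb F_5)$, the eight nontrivial characters of that group give
\[
\rho=\tfrac{1\pm\sqrt5}4,\quad\tfrac{1\pm\sqrt5}6,\quad\pm\tfrac14,\quad0,\quad-\tfrac16 .
\]
Only $\frac{1+\sqrt5}4=\cos\frac\pi5$ exceeds $0.55$.

Otherwise $\sigma$ has exact level $5^m$ with $m\ge2$. By Clifford's theorem, its restriction to the matrices congruent to $I$ modulo $5^{m-1}$ is a sum of eigenspaces of equal dimension, indexed by a nonzero conjugacy class in $\mathfrak{sl}_2(\mathbb F_5)$. Such a class has at least $12$ elements, of which $j_-^{-1}j_+$ fixes at most $4$. So $|\rho|\le\frac13$.
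\end{proof}

\subsection{Proof of Theorem~\ref{thm:rho}}
Let $V$ be irreducible and trivial on $W(q)$, and let $v=Pv$ be a unit vector with $Pav=\rho v$ and $\rho>0.55$. Let $P^+$ project onto the $PSL(2,\Z)$-invariants. Since $f$ commutes with $a$ and $P^+$, we have $P^+jv=\rho v$.

The restriction of $V$ to $W^+$ embeds in a representation of $SL(2,\Z[i]/q)$. There $P^+jP^+$ is a direct sum of tensor products of the operators $P_pjP_p$, so $\rho$ is a product of local eigenvalues. By Lemma~\ref{lem:local} all factors equal $1$, except possibly for a factor $\cos\frac\pi5$ at $p=5$. A local eigenvector with eigenvalue $1$ is fixed by $S$, $T$ and $j$. So either $V$ is trivial, or \eqref{eq:coef} holds on $W^+$ with the exceptional $\sigma$. As $fv=v$, in the second case $V$ is uniquely determined, is trivial on $W(5)$, and has dimension at most four.

For existence, induce $\sigma\otimes\bar\sigma$ from $W^+$ to $W$. If $v$ is the $H_5$-invariant vector, then $v+fv$ is an eigenvector of $PaP$ with eigenvalue $\cos\frac\pi5$. Thus some irreducible summand $V_*$ has this eigenvalue.

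Finally, in $V_*$ put $v_1=v$, $v_2=av_1$, $v_3=bv_2$, $v_4=cv_3$. These vectors are permuted by $S_4$ and have pairwise inner products $\cos\frac\pi5$, so they form a basis. \qed\medskip

We will need the geometry of $V_*$. The element $f$ fixes $v_1,v_2,v_3$. It acts nontrivially, since $cf$ has order dividing $5$ on $V_*$ and $c$ has order $2$. So $f$ is the reflection in the span of $v_1,v_2,v_3$, and $T$ has order $5$. The $v_i$ are the vertices of one tetrahedron of the $600$-cell. Polytopes arising from such modular reductions of Coxeter groups were studied by Monson and Schulte~\cite{MS}.

\section{General Levels}\label{sec:general}
Let $V$ be a congruence representation. Let $u:W_1D\to V$ be smooth, $W_1$-equivariant and compactly supported modulo $W_1$. Write
\[
w=u\cosh t=g+h,\qquad g=Pw.
\]
We cut $\F$ into the \emph{cusp} $y\ge1$ and the \emph{corner} $\K=\F\cap\{y<1\}$, and split \eqref{eq:Q} accordingly as $Q_{\rm cusp}+Q_\K$. For $y\ge1$ there is a Fourier expansion $w=\sum w_ke^{ikx}$, with $k\in\frac{2\pi}q\Z$ and $w_k=g_k+h_k$. Note that $g_k=0$ unless $k\in2\pi\Z$.

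\begin{Theorem}\label{thm:energy}
If $|h_0|^2\ge\frac9{31}|g_0|^2$ on $\{X=\frac12,\ y\ge1\}$, then $Q(u)\ge0$.
\end{Theorem}

For $-1\le\tau\le\frac12$, set
\begin{gather*}
\beta=\frac34+\frac1{1-\tau},\qquad\theta=0.672-0.055(1+\tau)^2,\\
d_0=0.0095\,\beta,\qquad d_1=0.013\,\beta-0.016\,\theta,\qquad L_k=\theta\,(1.2|k|-0.17)+d_1 .
\end{gather*}
Then $1.25\le\beta\le2.75$, $0.548<\theta\le0.672$ and $d_1>0$. Evaluating the Fourier coefficients at $y=1$, put
\[
B=\int_{-1}^{1/2}\Bigl(d_0|g_0|^2+\bigl(d_1-\tfrac\theta2\bigr)|h_0|^2+\sum_{k\ne0}L_k|w_k|^2\Bigr)d\tau .
\]
We prove Theorem~\ref{thm:energy} by showing that $Q_\K\ge-B$ (\S\ref{sec:corner}) and $Q_{\rm cusp}\ge B$ (\S\ref{sec:cusp}).

\subsection{The Modular Surface}
We use two facts about a congruence cover of the modular surface. Cusp forms have eigenvalue at least
\[
\lambda=\tfrac14-\nu^2=\tfrac{975}{4096},\qquad\nu=\tfrac7{64},
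\]
by Kim and Sarnak~\cite{KS}. On the orthogonal complement of the cusp forms and the constants, the spectrum is $[\frac14,\infty)$ \cite[Theorem 11.3]{Iwaniec}. We exploit the second fact by altering the constant term, in the manner of Lax and Phillips~\cite{LPbook}. Let $N(k)=\min(1.2|k|-0.17,\ |k|)$.

\begin{lemma}\label{lem:modular}
For each $\tau\le\frac12$, with the $h_k$ evaluated at $y=1$,
\[
2\int_\K\Bigl(|\nabla_zh|^2-\lambda\frac{|h|^2}{y^2}\Bigr)dx\,dy+\sum_{k\ne0}N(k)|h_k|^2\ge\frac12|h_0|^2 .
\]
\end{lemma}

\begin{proof}
We first find, for $k>0$, a decaying function $\eta_k$ with $\eta_k(1)=1$ and
\[
\int_1^\infty\bigl(\eta_k'^2+(k^2-\lambda y^{-2})\eta_k^2\bigr)dy\le N(k).
\]
The choice $e^{-k(y-1)}$ gives at most $k$. The choice $\sqrt yK_\nu(ky)/K_\nu(k)$ gives $M(k)-\frac12$, where $M=-kK_\nu'/K_\nu$ satisfies $kM'=M^2-k^2-\nu^2$. For large $k$ we have $M<1.2k+0.33$. At a point of equality we would have
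\[
k(M'-1.2)=0.44k^2-0.408k+0.33^2-\nu^2>0,
\]
as this quadratic has negative discriminant. That is impossible at the largest such point. So $M<1.2k+0.33$ for all $k$, and one of the two choices works.

Now alter $h$ on $y\ge1$ to $h_0\eta(y)+\sum_{k\ne0}h_k\eta_{|k|}(y)e^{ikx}$, where $\eta$ has bounded support and $\eta(1)=1$, and extend equivariantly under $W_1$. The result is an $H^1$ function on a congruence surface. Its mean is $W_1$-invariant and lies in $(1-P)V$, so it vanishes. The form $\int(|\nabla\cdot|^2-\lambda|\cdot|^2)$ is therefore at least $\frac14-\lambda$ times the squared norm of the noncuspidal part, and that part has constant term $h_0\eta$. Hence the left side of the lemma is at least
\[
-|h_0|^2\int_1^\infty\Bigl(\eta'^2-\frac{\eta^2}{4y^2}\Bigr)dy=|h_0|^2\Bigl(\frac12-\int_1^\infty y\bigl((\eta/\sqrt y)'\bigr)^2dy\Bigr).
\]
The last integral can be made arbitrarily small.
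\end{proof}

\subsection{The Corner}\label{sec:corner}

\begin{lemma}
We have $Q_\K\ge-B$.
\end{lemma}

\begin{proof}
Fix $z\in\K$, so that $\frac12<\vf\le1/\sqrt3$. Define the continuous function
\[
\alpha(\tau)=\begin{cases}\frac14+(\vf-\frac13)(1+\tau),&-1\le\tau\le\frac12,\\ \vf+\frac12(\vf-\tau),&\frac12\le\tau\le\vf.\end{cases}
\]
The quantity $\alpha'+(\alpha^2-\frac1{16})/(1-\tau^2)$ is at most $\mu:=(\vf-\frac13)\beta$ for $\tau<\frac12$, because $\vf-\frac13<\frac14$. It is negative for $\tau>\frac12$, where $\alpha<0.617$ and $1-\tau^2\ge\frac23$. Insert
\[
(1-\tau^2)|w_\tau|^2\ge\alpha\,\partial_\tau|w|^2-\frac{\alpha^2|w|^2}{1-\tau^2}
\]
into \eqref{eq:Q} and integrate by parts. Since $\alpha(\vf)=\vf$, we get
\begin{equation}\label{eq:slices}
Q_\K\ge\int_{-1}^{1/2}2\int_\K\Bigl(|\nabla_zw|^2-\mu\frac{|w|^2}{y^2}\Bigr)dx\,dy\,d\tau .
\end{equation}

Now fix $\tau$. Let $\phi$ be $g$ or $h$, and let $m(y)$ be a weight with $0\le m\le0.68$. By Cauchy--Schwarz,
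\[
|\phi(x+iy)|^2\le1.03\,|\phi(x+i)|^2+35(1-y)\int_y^1|\phi_y|^2 .
\]
As $\int_{\sqrt3/2}^1(1-y)y^{-2}dy<0.011$, it follows that
\[
2\int_\K m\frac{|\phi|^2}{y^2}\le0.3\cdot2\int_\K|\nabla_z\phi|^2+1.03\cdot2\int_0^{1/2}\omega(x)|\phi(x+i)|^2dx,
\]
where $\omega(x)=\int_{\sqrt{1-x^2}}^1m\,y^{-2}dy$. Extend $\omega$ to an even $1$-periodic function. Its maximum is $\omega(\frac12)$; let $\bar\omega$ be its mean. Multiplication by $\omega$ does not couple two distinct frequencies in $(-\pi,\pi)$. So for every $\epsilon>0$,
\[
2\int_0^{1/2}\omega|\phi(x+i)|^2dx\le(1+\epsilon)\,\bar\omega\sum_{|k|<\pi}|\phi_k|^2+(1+\epsilon^{-1})\,\omega(\tfrac12)\sum_{|k|\ge\pi}|\phi_k|^2 .
\]
The constants are linear in $m$, with the values
\[
\begin{array}{c|cc}
m&\bar\omega&\omega(\frac12)\\ \hline
1&\frac\pi3-1=0.047197\dots&0.154700\dots\\
\vf-\frac13&\frac{\log3-1}4-\frac13(\frac\pi3-1)=0.008920\dots&0.031766\dots
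\end{array}
\]

For $g$, take $m=\mu$ and $\epsilon=\frac1{30}$. The contribution of $g$ to the slice in \eqref{eq:slices} is then at least
\[
-d_0|g_0|^2-2.8\sum_{k\ne0}|g_k|^2 .
\]
For $h$, use $\theta$ times Lemma~\ref{lem:modular}. This leaves the fraction $1-\theta>0.3$ of the gradient term and the weight $m=\mu-\theta\lambda\ge0$, for which we take $\epsilon=\frac25$. The contribution of $h$ is at least
\[
\bigl(\tfrac\theta2-d_1\bigr)|h_0|^2-\sum_{0<|k|<\pi}L_k|h_k|^2-\sum_{|k|\ge\pi}\bigl(\theta|k|+\tfrac14\bigr)|h_k|^2 .
\]
Finally, $\theta>0.548$ gives $L_k\ge2.8$ for $|k|\ge2\pi$, and $L_k\ge\theta|k|+\frac14$ for $|k|\ge\pi$.
\end{proof}

\subsection{The Cusp}\label{sec:cusp}
We now work in the region $\Omega=\{X\le\frac12,\ y\ge1,\ Z>0\}$ of the Euclidean $(X,Z)$-plane. For $s\in\{0,\frac12,1\}$, let $R_s$ be the distance to $(s,0)$, and put $e_s=\nabla R_s$ and $\psi_s=R_s^{-3/2}$. Define
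\begin{gather*}
\Psi_1=1.055\,\psi_0+0.62\,\psi_{1/2}+0.65\,\psi_1,\qquad\Psi_2=0.1\,\psi_0+0.4\,\psi_{1/2}+\psi_1,\\
\Psi_3=\psi_0+\psi_{1/2}+\psi_1,\qquad\Sigma=\sum_s\psi_s\,e_s\cdot e_0 .
\end{gather*}
On the arc $y=1$ we have $R_s^2=1-2s\tau+s^2$ and $e_s\cdot e_0=(1-s\tau)/R_s$. So there, with $\xi=\frac54-\tau$,
\begin{gather*}
\psi_0=1,\qquad\psi_{1/2}=\xi^{-3/4},\qquad\psi_1=(2-2\tau)^{-3/4},\\
\Sigma=1+\tfrac12(2-2\tau)^{-1/4}+\tfrac12\xi^{-1/4}+\tfrac38\xi^{-5/4}.
\end{gather*}

\begin{lemma}\label{lem:table}
The following functions are positive for $y=1$, $-1\le\tau\le\frac12$:
\begin{align*}
F_1&=0.79125+0.34875\,\xi^{-7/4}-(\tfrac12+d_0)\Psi_1,\\
F_2&=0.075+0.225\,\xi^{-7/4}-(\tfrac12+d_1-\tfrac\theta2)\Psi_2,\\
F_3&=\tfrac{23}{32}+\tfrac{69}{128}\,\xi^{-7/4}-(\tfrac{17}{32}+d_1-0.17\,\theta)\Psi_3,\\
F_4&=0.7\,\Sigma-\theta\,\Psi_3 .
\end{align*}
\end{lemma}

\begin{proof}
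Here are the integer parts of $1000F_i$.
\[
\begin{array}{c|cccccccccc}
\tau&-1&-\frac34&-\frac12&-\frac14&-\frac18&0&\frac18&\frac14&\frac38&\frac12\\ \hline
F_1&45&35&24&16&12&11&13&20&35&66\\
F_2&15&16&16&15&15&16&17&21&29&43\\
F_3&47&37&25&15&12&11&15&27&53&103\\
F_4&53&33&21&16&16&18&20&24&26&25
\end{array}
\]
For $i\le3$, the subtracted term is a product of two positive, increasing, convex functions of $\tau$, so $F_i''\le2.6\,\xi^{-15/4}$. Also
\[
F_4''\le0.7\,\Sigma''+0.22(1+\tau)\Psi_3'+0.11\,\Psi_3 .
\]
Both upper bounds increase with $\tau$, and both are less than $4\xi^{-3}$ at each listed point. Between consecutive points at distance $\ell$, the function $F_i$ therefore lies at most $\ell^2/(2\xi^3)$ below its chord, with $\xi$ taken at the right endpoint. This is less than $0.01$ on $[-1,\frac14]$ and less than $0.019$ on $[\frac14,\frac12]$.
\end{proof}

\begin{lemma}
Under the hypothesis of Theorem~\ref{thm:energy}, $Q_{\rm cusp}\ge B$.
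\end{lemma}

\begin{proof}
Let $u_k=w_k/\cosh t=Z^{5/4}\chi_k$. By Parseval and an integration by parts, $Q_{\rm cusp}=\sum Q_k$, where
\[
Q_k=\int_\Omega\bigl(|\nabla\chi_k|^2+k^2|\chi_k|^2\bigr)Z^{3/2}dX\,dZ-\frac54\int_{y=1}|w_k|^2d\tau .
\]
We use the vector field form of Hardy's inequality. Put $\Div Y=Z^{-3/2}\operatorname{div}(Z^{3/2}Y)$. Suppose that
\begin{equation}\label{eq:field}
\Div Y-|Y|^2+k^2\ge0\quad\text{on }\Omega .
\end{equation}
Then $|\nabla\chi|^2\ge-Y\cdot\nabla|\chi|^2-|Y|^2|\chi|^2$ and the divergence theorem give
\begin{equation}\label{eq:hardy}
Q_k\ge\int_{y=1}\bigl(Y\cdot e_0-\tfrac54\bigr)|w_k|^2d\tau-\int_{X=1/2}Y_X\,|u_k|^2\frac{dZ}Z,
\end{equation}
where $Y_X$ is the $X$-component of $Y$. Note that $\Div e_s=5/(2R_s)$ and $\Div\nabla\psi_s=0$.

\emph{The constant term.} We treat $g_0$ with $Y=-\nabla\log\Psi_1$, and $h_0$ with $Y=-\nabla\log\Psi_2$. Both fields give equality in \eqref{eq:field}. On $y=1$ we have
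\[
-\nabla\psi_s\cdot e_0=\tfrac34\psi_s+\tfrac34(1-s^2)R_s^{-7/2}.
\]
So $F_1>0$ and $F_2>0$ say that $Y\cdot e_0-\frac54$ exceeds $d_0$ and $d_1-\frac\theta2$, respectively. On $X=\frac12$ we have $\Psi_1=1.55\,\Psi_2$, $\partial_X\Psi_1=-0.45\,\partial_X\Psi_2$ and $\partial_X\Psi_2>0$. The two integrands on $X=\frac12$ thus add up to a positive multiple of $|h_0|^2-\frac9{31}|g_0|^2$, which is nonnegative.

\emph{The other terms.} Let $p_s=\psi_s/\Psi_3$, and put
\[
E=\sum_sp_s\frac{e_s}{R_s},\qquad E'=\sum_sp_se_s,\qquad Y=\tfrac{23}{16}E+0.84\,|k|\,E'.
\]
From $\nabla p_s=-\frac32p_s(e_s/R_s-E)$ we find
\[
\Div E=\tfrac32|E|^2,\qquad\Div E'=\sum_s\frac{p_s}{R_s}+\tfrac32E\cdot E'.
\]
As $|E'|\le1$ and $\sum p_s/R_s\ge|E|$, the left side of \eqref{eq:field} is at least
\[
\tfrac{23}{256}|E|^2-0.315\,|k||E|+0.2944\,k^2\ge0 .
\]
By symmetry, $Y_X=0$ on $X=\frac12$. On $y=1$, the inequalities $F_3>0$ and $F_4>0$ say that
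\[
\tfrac{23}{16}E\cdot e_0-\tfrac54>d_1-0.17\,\theta,\qquad0.84\,E'\cdot e_0>1.2\,\theta .
\]
So \eqref{eq:hardy} gives $Q_k\ge\int_{y=1}L_k|w_k|^2d\tau$. This proves the lemma, and with it Theorem~\ref{thm:energy}.
\end{proof}

\section{Level Five}\label{sec:five}

\subsection{A Test Function}

\begin{lemma}\label{lem:test}
The spectrum of $V_*$ contains a point below $\frac{15}{16}$.
\end{lemma}

\begin{proof}
Put $\kappa=2\pi/5$. Write $v_i=\cos\frac\pi5\,v_1+\sin\frac\pi5\,n_i$ for $i=2,3,4$. The unit vectors $n_i$ have pairwise inner products $1/\sqrt5$. So there is an orthonormal basis $v_1,\mathbf e_0,\mathbf e_1,\mathbf e_2$ with
\[
n_2=\mathbf e_0,\qquad n_3=\frac{\mathbf e_0+2\mathbf e_1}{\sqrt5},\qquad n_4=\frac{\mathbf e_0+2\cos\kappa\,\mathbf e_1+2\sin\kappa\,\mathbf e_2}{\sqrt5}.
\]
Let $J(x)=(1-x^2)^{3/4}/\cos\kappa x$. Given real functions $G,H$ of $(\vf,\tau)$ which agree on $\tau=\vf$, define on $D$
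\[
w=G\,v_1+H\tan\tfrac\pi{10}\Bigl(\mathbf e_0+\tfrac{\sqrt5-1}2(2\vf)^{3/2}J(x)\,(\cos\kappa x\,\mathbf e_1+\sin\kappa x\,\mathbf e_2)\Bigr).
\]
On the walls $\tau=\vf$, $|z|=1$, $x=\frac12$ and $x=0$, this vector is orthogonal to $v_1-v_2$, $v_2-v_3$, $v_3-v_4$ and $\mathbf e_2$, respectively. It is therefore fixed there by $a$, $b$, $c$ and $f$, and $u=w/\cosh t$ extends to a continuous equivariant function on $\h^3$.

For $\tau\ge0$, take
\[
G=\vf^{1/4}\bigl(1-0.35(\vf-\tau)\bigr),\qquad H=\vf^{1/4}\bigl(1-0.75(\vf-\tau)\bigr).
\]
Let $G_0,H_0$ be the values at $\tau=0$. For $\tau\le0$, take
\[
G=e^{t/4}\bigl(0.61+(G_0-0.61)(1+\tfrac\tau4)\bigr),\qquad H=e^{t/4}H_0\,(1+\tfrac\tau4).
\]
Then $u\in H^1(D)$, and it remains to show that $Q(u)<0$.

For a function $e^{t/4}\eta(\tau)$, the first two terms of \eqref{eq:Q} contribute $\frac14\eta(0)^2+\int_{-1}^0e^{t/2}(1-\tau^2)\eta'^2d\tau$ over $\tau\le0$. The moments $m_l=\int_{-1}^0|\tau|^le^{t/2}d\tau$ are
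\[
m_0=\frac{\pi+2\log(1+\sqrt2)}{2\sqrt2}-1=0.73394\dots,\quad m_1=\frac12-\frac{m_0}4,\quad m_2=\frac{m_0}3-\frac{m_1}6 .
\]
Hence
\[
\frac1{16}\int_{-1}^0e^{t/2}(1-\tau^2)\,d\tau<A_1:=0.0339,\qquad\int_{-1}^0e^{t/2}(1+\tfrac\tau4)^2d\tau<A_2:=0.5878 .
\]
Consider a scalar function built like $H$, with exponent $p$ in place of $\frac14$ and slope $r$ in place of $0.75$. Since $(1-\tau^2)^{-1}\le1+\frac32\tau^2$ on $[0,\vf]$, its bracket in \eqref{eq:Q} is at most $\vf^{2p}$ times
\begin{multline*}
(\tfrac14+A_1)(1-r\vf)^2+A_2\bigl(p-(p+1)r\vf\bigr)^2+r^2\bigl(\vf-\tfrac{\vf^3}3\bigr)-\vf\\
+\tfrac1{16}\bigl(\vf-r\vf^2+(\tfrac{r^2}3+\tfrac12)\vf^3\bigr)+p^2\vf-p(p+2)r\vf^2+(\tfrac{p^2}3+p+1)r^2\vf^3 .
\end{multline*}
For $G$ the same holds, with the $A_1$ term replaced by $A_1(G_0-0.61)^2$.

For the component in the $(\mathbf e_1,\mathbf e_2)$-plane we have $p=\frac74$. In the expansion $\log J=0.0395\ldots x^2-0.167\ldots x^4-\cdots$, all later coefficients are negative. So $J^2<1.005$ on $[0,\frac12]$, and $|J'/J|\le1-\kappa\tan\frac\pi5<0.0871$. The $x$-derivative therefore adds at most
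\[
0.3967\,\vf^{3/2}\bigl(A_2(1-r\vf)^2+\vf-r\vf^2+\tfrac{r^2}3\vf^3\bigr),
\]
and the whole component carries the factor $2(\sqrt5-1)^2J^2<3.072$.

Rounding coefficients up, the bracket in \eqref{eq:Q} is at most
\[
\mathcal E=\mathcal E_1+\tan^2\tfrac\pi{10}\,(\mathcal E_2+3.072\,\mathcal E_3),
\]
where
\begin{align*}
\mathcal E_1&=\vf^{1/2}(0.2868-1.0560\vf-0.0756\vf^2+0.1487\vf^3)+A_1(G_0-0.61)^2,\\
\mathcal E_2&=\vf^{1/2}(0.3207-1.0138\vf+0.2076\vf^2+0.5704\vf^3),\\
\mathcal E_3&=\vf^{3/2}(0.2332+0.0470\vf+1.9177\vf^2\\
&\hspace{8em}-1.9071\vf^3-2.3086\vf^4+1.9766\vf^5)>0 .
\end{align*}
As $dy/y^2=-2\,d\vf$, the number $\frac12Q(u)$ is at most the mean over $0\le x\le\frac12$ of $\int_0^{\vf(x)}\mathcal E\,d\vf$, where $\vf(x)=1/(2\sqrt{1-x^2})$. The function $\mathcal E$ decreases on $[\frac12,1/\sqrt3]$, and the mean of $\vf(x)$ is $\pi/6$. By Jensen's inequality, $\frac12Q(u)\le\int_0^{\pi/6}\mathcal E\,d\vf$.

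To six decimals, the integrals of $\vf^{l+1/2}$ over $[0,\frac\pi6]$, for $l=0,\dots,6$, are
\begin{gather*}
0.252584,\quad0.079352,\quad0.029677,\quad0.012086,\\
0.005178,\quad0.002294,\quad0.001041,
\end{gather*}
and that of $(G_0-0.61)^2$ is $0.005054$. The integrals of $\mathcal E_1,\mathcal E_2,\mathcal E_3$ are thus less than $-0.01162$, $0.01362$ and $0.02997$. Since $\tan^2\frac\pi{10}<0.1056$,
\[
\tfrac12Q(u)<-0.01162+0.1056\,(0.01362+3.072\cdot0.02997)<-0.0004 . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $V$ be an irreducible congruence representation, and let $u$ be smooth, $W$-equivariant and compactly supported modulo $W$. Such functions are dense in the domain of $Q$. On the plane $X=\frac12$ every value of $w$ is fixed by $a$, and hence so is $w_0$.

Suppose $V$ is neither trivial nor $V_*$. By Theorem~\ref{thm:rho} and \eqref{eq:angle}, we have $|h_0|^2\ge\frac{0.45}{1.55}|g_0|^2=\frac9{31}|g_0|^2$ on that plane. By Theorem~\ref{thm:energy}, $V$ has no spectrum below $\frac{15}{16}$.

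Now let $V=V_*$. Then \eqref{eq:angle} gives $|h_0|^2\ge\tan^2\frac\pi{10}\,|g_0|^2$. So Theorem~\ref{thm:energy} applies to $\sqrt\epsilon\,Pu+(1-P)u$, where $\epsilon=\frac{31}9\tan^2\frac\pi{10}=0.3636\dots$. Consequently
\[
Q(u)\ge(1-\epsilon)\,Q(Pu).
\]
The range of $P$ is the line through $v_1$. We may therefore regard $Pu$ as a scalar function on $D$, and extend it by reflection to a $W$-invariant one. By Theorem~\ref{thm:kkl}, $Q$ has just one negative direction on such functions. So $V_*$ has at most one eigenvalue below $\frac{15}{16}$, counted with multiplicity. By Lemma~\ref{lem:test} it has exactly one, which we call $\lambda_*$. Since $|Pu|\le|u|$, the same inequality gives
\[
\lambda_*\ge\tfrac{15}{16}-(1-\epsilon)\bigl(\tfrac{15}{16}-\lambda_0\bigr)>0.917 .
\]

We conclude that for any subgroup $\Gamma$ of $W$ containing some $W(q)$, the spectrum below $\frac{15}{16}$ consists of $\lambda_0$, and of $\lambda_*$ with multiplicity $\dim V_*^\Gamma$. Take $\Gamma=\A(q)$ and use \eqref{eq:levels}. If $5\mid q$, then $\Gamma$ acts trivially on $V_*$. If $5\nmid q$, then $T^{16q}\in\Gamma$ acts nontrivially. As $\Gamma$ is normal in $W$ and $V_*$ is irreducible, this forces $V_*^\Gamma=0$. \qed

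\subsection{Proof of Theorem~\ref{thm:bends}}
It suffices to find an element of $\A_{\mathbf b}(q)$ with no fixed vector in $V_*$. Over $\Z_5$, the lattice of \S\ref{sec:sym} and its dual become the $2\times2$ matrices, with $\gamma$ acting by $M\mapsto\gamma_+M\gamma_-^{t}$. The quadruple $\mathbf b$ becomes a matrix of rank one. It is thus fixed by $(n,I)\in G_5$ for some unipotent $n$ which is nontrivial modulo $5$.

By the strong approximation theorem of Fuchs~\cite{Fuchs}, the closure in $\prod_pG_p$ of the preimage of $\A\cap W^+$ contains the factor $G_p$ for every $p\ge5$. So $\A_{\mathbf b}(q)$ contains an element congruent to $(n,I)$ modulo $5$. This element acts on $V_*\cong\sigma\otimes\bar\sigma$ as $\sigma(n)\otimes I$, and all its eigenvalues are primitive fifth roots of unity. \qed

\end{document}
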